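\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Example}[Theorem]{Example}
\newcommand{\cO}{\mathcal O}
\newcommand{\TT}{\mathbb T}
\newcommand{\wt}{{\tt wt}}
\newcommand{\sh}{{\tt sh}}
\newcommand{\GW}{{\rm GW}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}
\title{Equivariant quantum $K$-theoretic Schubert calculus\\
for maximal orthogonal Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Littlewood-Richardson rule for the torus-equivariant quantum
$K$-theory of maximal orthogonal Grassmannians. Every Schubert structure
constant, in every degree, is expressed as a cancellation-free sum over
sequences of moves on signed permutations. In particular, the equivariant
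positivity conjecture stated in [Buch-Chaput-Mihalcea-Perrin '18] holds for
these spaces. The proof is by wall-crossing for Demazure operators acting on
the $K$-theory of $X\times X$.
\end{abstract}
\maketitle

\section{Introduction}

E.~Clifford, H.~Thomas and A.~Yong \cite{CTY} proved a Littlewood-Richardson
rule for the $K$-theory of maximal orthogonal Grassmannians. They pointed out
that no rule had even been conjectured for the equivariant theory, the quantum
theory, or any combination of these with $K$-theory. We give a rule for the
combination of all three.

\subsection{Main results}
Fix $n\geq2$ and the ordered alphabet $1<\dots<n<\bar n<\dots<\bar1$, with
$\bar{\bar\imath}=i$. Give $\mathbb C^{2n}$ a basis $(e_v)$ indexed by this
alphabet, and the symmetric form pairing $e_v$ with $e_{\bar v}$. Let
\[X=OG(n,2n)\cong OG(n-1,2n-1)\]
be the component of the variety of maximal isotropic subspaces that contains
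$E={\rm span}(e_1,\dots,e_n)$. The diagonal torus $\TT\subset SO(2n)$ acts on
$e_v$ with weight $\varepsilon_v=-\varepsilon_{\bar v}$. In its representation
ring $R$, put $x^\gamma=[\mathbb C_{-\gamma}]$ and $x_v=x^{\varepsilon_v}$. The
simple roots are $\alpha_i=\varepsilon_i-\varepsilon_{i+1}$ for $i<n$, and
$\alpha_n=\varepsilon_{n-1}+\varepsilon_n$.

Schubert varieties are indexed by strict partitions
$\lambda\subseteq(n-1,\dots,1)$. The {\bf binary word} of $\lambda$ has length
$n$ and an even number of zeros, and its zeros before position $n$ are in the
positions $n-\lambda_j$. The corresponding $\TT$-fixed point contains $e_i$ if
the $i$-th bit is $1$, and $e_{\bar\imath}$ otherwise. Let $X_\lambda$ be the
Borel-stable Schubert variety of dimension $|\lambda|$. Let $\cO^\lambda$ be the
class of the structure sheaf of the opposite Schubert variety, of codimension
$|\lambda|$. The {\bf structure constants} of the equivariant quantum
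$K$-theory ring $QK_\TT(X)$ are defined by
\[\cO^\lambda\star\cO^\mu=\sum_{\nu,d}C_{\lambda,\mu}^{\nu,d}\,q^d\,\cO^\nu,
\qquad C_{\lambda,\mu}^{\nu,d}\in R.\]
They vanish for $d>n/2$ \cite[Theorem~1]{BCMP1}, so we assume $0\leq d\leq n/2$.

The pair $\lambda,\mu$ is encoded by a word $\lambda\circ\mu$ of length $n$. Its
$i$-th letter is $1$, $+$, $-$ or $0$ according as the $i$-th bits of $\lambda$
and $\mu$ are $(1,1)$, $(1,0)$, $(0,1)$ or $(0,0)$. The pair $\nu,d$ is encoded
as follows. Let $w_1<\dots<w_n$ index the basis vectors in the fixed point of
$\nu$, and set
\[S(\nu,d)=(w_{2d+1}\cdots w_n\mid\ \mid w_1\cdots w_{2d}).\]
This is a {\bf state}, that is, a signed permutation cut into three parts.
Section~2 lists the {\bf moves} that can be applied to states. A move may write
one of the letters $1,+,-,0$. Its weight is $1$, $x^\gamma$ or $x^\gamma-1$,
where $\gamma$ is a positive root, and the last kind of weight occurs only for
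the move (M3). A {\bf reduction} is a sequence of moves ending at the empty
state. Its weight $\wt$ is the product of the weights of its moves.

\begin{Theorem}\label{thm:main}
We have
\[C_{\lambda,\mu}^{\nu,d}=(-1)^{|\nu|-|\lambda|-|\mu|}\sum_{\mathcal R}\wt(\mathcal R),\]
where $\mathcal R$ runs over the reductions of $S(\nu,d)$ that write the word
$\lambda\circ\mu$.
\end{Theorem}

\begin{Corollary}\label{cor:count}
In the non-equivariant ring $QK(X)$, the coefficient of $q^d\cO^\nu$ in
$\cO^\lambda\star\cO^\mu$ is $(-1)^{|\nu|-|\lambda|-|\mu|}$ times the number of
reductions of $S(\nu,d)$ that write $\lambda\circ\mu$ and do not use {\rm (M3)}.
\end{Corollary}

\begin{Corollary}\label{cor:pos}
$(-1)^{|\nu|-|\lambda|-|\mu|}C_{\lambda,\mu}^{\nu,d}\in
\mathbb N[x^{\alpha_1}-1,\dots,x^{\alpha_n}-1]$.
\end{Corollary}

\begin{Example}
Let $n=3$, so that $X=\mathbb P^3$, and let $\lambda=\mu=(2)$. Exactly one
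reduction of $S(\emptyset,1)$ writes $\lambda\circ\mu=010$. In the notation of
Section~2, it is
\[(3\mid\ \mid1\,2)\xrightarrow{\rm U7}(3\,\bar2;1)\xrightarrow{\rm M4}
(2\,\bar3;0)\xrightarrow{\rm M0}(2\,\bar3)\xrightarrow{\rm U1}(\bar3)
\xrightarrow{\rm U2}(\emptyset;0)\xrightarrow{\rm M0}\emptyset .\]
The first two moves have weights $x_1x_2$ and $x_1/x_2$, and the others have
weight $1$. Thus $C_{(2),(2)}^{\emptyset,1}=x_1^2$.\qed
\end{Example}

To our knowledge, the earlier cancellation-free formulas for the quantum
$K$-theory of $X$ all require one factor to be of a special kind. A.~Buch,
P.-E.~Chaput, L.~Mihalcea and N.~Perrin \cite{BCMP2} gave an equivariant
Chevalley formula. Buch, Chaput and Perrin \cite{BCP} gave Seidel and Pieri
formulas for $QK(X)$.

Since $q$ has even degree $2n-2$, Corollary~\ref{cor:pos} is the positivity
conjecture of \cite[Section~2]{BCMP2} for $X$. The case $d=0$ is due to
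D.~Anderson, S.~Griffeth and E.~Miller \cite{AGM}, and the non-equivariant case
is proved in \cite{BCMP3}. Both proofs are geometric and do not supply a rule.
For ordinary Grassmannians, there are complete rules in equivariant $K$-theory
\cite{PY} and in equivariant quantum cohomology \cite{Buch}. See \cite{BM,GKM,Ham}
for their quantum $K$-theory. We do not treat Lagrangian Grassmannians.

\subsection{Organization of the proof}
For fixed $\nu$ and $d$, the constants $C_{\lambda,\mu}^{\nu,d}$ are the
coordinates of one class in $K_\TT(X\times X)$. We attach a class to every state,
and show that the class of $S(\nu,d)$ is this one. We then prove a recursion for
these classes whose terms are the moves. No Pieri rule or associativity argument
is needed.

The class of a state is obtained by applying a product of Demazure operators,
twisted according to an alcove. The main point is the choice of alcove. With our
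choice, each wall that contributes a correction term is crossed in the same
direction, and this forces the signs to agree.

The wall-crossing formula is a form of the alcove path calculus of C.~Lenart and
A.~Postnikov \cite{LP}; see also \cite{Ram}. The recursion is modeled on
A.~Lascoux's transition formula \cite{Las}, and its chains resemble those in the
Pieri rule of \cite{LS}. Left Demazure operators are used to prove product rules
in type $A$ in \cite{FGX}. Our signs and pairs imitate the clan notation for
Borel orbits. For such orbits in $X\times X$, see \cite{AP}.

Section~2 defines the moves. Section~3 develops the operators, and Section~4
contains the geometry. Section~5 proves the recursion and the main results.

\section{States and moves}

Let $1\leq k\leq n+1$ and $N=n-k+1$. A {\bf signed permutation} of
$\{k,\dots,n\}$ is a sequence $y=y_1\cdots y_N$ containing exactly one of
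$i,\bar\imath$ for each $k\le i\le n$. Its {\bf length} is the type $D$ length
\[\ell(y)=\#\{i<j:y_i>y_j\}+\#\{i<j:y_i>\overline{y_j}\}.\]
For positions $p\neq j$, the {\bf exchange} $(p\ j)$ swaps $y_p$ and $y_j$. The
exchange $(p\ \bar\jmath)$ replaces $y_p,y_j$ by $\overline{y_j},\overline{y_p}$.
Let $L$ be a list of positions, possibly barred. A {\bf $p$-chain along $L$} is a
subsequence $j_1,\dots,j_s$ of $L$, possibly empty, such that each of the
successive exchanges $(p\ j_1),\dots,(p\ j_s)$ lowers the length by exactly one.

A {\bf state at level $k$} is such a $y$, cut into three consecutive and possibly
empty parts
\[S=(\text{\bf head}\mid\text{\bf body}\mid\text{\bf tail}).\]
The head has size $a$, and the tail has even size $m$. The body is divided into
blocks. A block is either a {\bf signed entry} $v^+$ or $v^-$, or a {\bf pair}
$[u\ v]$, whose two positions are its {\bf opener} and {\bf closer}. The
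{\bf shape} of $S$ is the word $\sh(S)=1^a\,\omega\,0^m$, where $\omega$ records
the sign of each signed entry and records $01$ for each pair. Exchanges alter the
entries and leave the shape fixed. We omit empty parts at the end of a state.

We call $S$ {\bf admissible} if its head increases, each pair $[u\ v]$ has $u<v$,
and its tail is empty or satisfies $z_1<\dots<z_m$ and $z_{m-1}<\overline{z_m}$.
In an admissible tail, the entries increase even when bars are ignored, and only
the last one can be barred. A {\bf marked state at level $k$} is $(S;r)$, where
$S$ is a state at level $k+1$ and $0\leq r\leq a$. It is admissible if $S$ is.

Openers and tail positions are {\bf low}. All other positions are {\bf high}.
Define a total order $\prec$ on positions by listing, from smallest to largest,
\begin{center}
the tail from left to right, then the openers from right to left,\\
then the high positions from left to right.
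\end{center}

Three of the moves use the following operation. Let $S$ be any state at level
$k+1$, and let $r$ be a position in its head. Form three lists:
\begin{itemize}
\item[$L_1$:] the high positions to the right of $r$, from left to right;
\item[$L_2$:] the $\bar\jmath$ for all positions $j\neq r$, with $j$ in
$\prec$-decreasing order;
\item[$L_3$:] the low positions, in $\prec$-increasing order.
\end{itemize}
Let $L$ be a final segment of the concatenation $L_1L_2L_3$. To {\bf release $r$
along $L$}, first apply an $r$-chain along $L$. Then slide the entry now in
position $r$ to the left for as long as its left neighbor is larger. If it stops
in position $h$, give the result the mark $h-1$. The weight of the release is
$x_k/x_v$, where $v$ is the entry in position $r$ after the exchanges taken from
$L_1L_2$ and before those taken from $L_3$.

The moves from an admissible unmarked state at level $k$ depend on where $k$ or
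$\bar k$ occurs.
\begin{itemize}
\item[(U1)] The head begins with $k$. Delete it and write $1$.
\item[(U2)] The head ends with $\bar k$. Delete it and give the result the mark
$a-1$.
\item[(U3)] The body begins with $k^{\pm}$. Delete it and write its sign.
\item[(U4)] The body contains adjacent blocks $v^{\mp}\,k^{\pm}$. Either replace
them by $k^\mp\,v^\pm$, or replace them by $[k\ v]$. In the second case, let $p$
be the new opener, and apply a $p$-chain along the positions to the left of $p$,
listed in $\prec$-decreasing order.
\item[(U5)] The tail is empty and the body ends with $\bar k^{\pm}$. Replace this
block by $k^\mp$.
\item[(U6)] There is a pair $[k\ v]$, and $v$ exceeds every body entry to the
left of this pair. Delete the pair and append $v$ to the head. Release its
position along $L_1'L_2L_3$, where $L_1'$ is the part of $L_1$ whose entries
stood to the right of the pair.
\item[(U7)] The tail begins with $k\,v$, and $\bar v$ exceeds every body entry.
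Delete $k$ and $v$, append $\bar v$ to the head, and release its position along
$L_3$.
\end{itemize}
The moves from an admissible marked state $(S;r)$ at level $k$ are these.
\begin{itemize}
\item[(M0)] If $r=0$: erase the mark and write $0$.
\item[(M1)] If $r\geq1$: move $y_r$ to the start of the body and give it either
sign. Erase the mark and write the opposite sign.
\item[(M2)] If $r\geq2$: move $y_1$ and $y_r$ to the start of the body, as a pair
$[y_1\ y_r]$. Erase the mark and write $1$.
\item[(M3)] If $r\geq1$: lower the mark to $r-1$. The weight is $x_k/x_{y_r}-1$.
\item[(M4)] If $r\geq1$: release $r$ along $L_1L_2L_3$, using a nonempty chain.
\end{itemize}
A move is allowed only if its outcome is admissible. Different chains give
different moves. The moves (U6), (U7) and (M4) have the weight of their release,
and all unspecified weights are $1$. A nonempty state from which no move is
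allowed has no reductions, and neither does an inadmissible state.

Every sequence of moves is finite. Indeed, writing a letter raises the level.
Within a level, (U5) occurs at most once, (U4) lowers $\ell(y)$, a mark is created
at most once, and (M3) and (M4) lower the mark.

\begin{Example}
Take $n=6$, $d=0$, $\lambda=\mu=(3,1)$ and $\nu=(5,3,1)$. Then
$\lambda\circ\mu=110101$ and $S(\nu,0)=(2\,4\,\bar6\,\bar5\,\bar3\,\bar1)$. There
are six ways to write the first two letters without using (M3). They lead to
\[(\bar6\,\bar3\mid[4\ \bar5]),\quad(6\,\bar3\mid[4\ 5]),\quad
(\bar6\,\bar4\mid[3\ \bar5]),\quad(\bar5\,\bar4\mid[3\ \bar6]),\quad
(6\,\bar4\mid[3\ 5])\text{ (twice)}.\]
Each of these writes $0101$ in exactly one way without (M3). The non-equivariant
constant is therefore $-6$, in agreement with the example in
\cite[Section~1]{CTY}.\qed
\end{Example}

\section{The wall-crossing argument}

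\subsection{Local relations}
Let $\widehat X$ be the union of both components of the variety of maximal
isotropic subspaces. Its Schubert varieties $X_u$ are indexed by all binary words
$u$ of length $n$. The classes $I_u=[\cO_{X_u}(-\partial X_u)]$ form an $R$-basis
of $K_\TT(\widehat X)$. Thus $M=K_\TT(\widehat X\times\widehat X)$ has the basis
$I_{u\circ v}=I_u\boxtimes I_v$, indexed by words in $1,+,-,0$.

The group of signed permutations acts on these modules through $O(2n)$,
semilinearly over $R$. It is generated by the reflections $s_i=s_{\alpha_i}$ and
the sign change $\sigma$ of the last index, which has length zero. We have
$s_n=\sigma s_{n-1}\sigma$. The element $\sigma$ inverts $x_n$ and flips the last
bit. On the last letter of a basis element of $M$, it therefore acts by
$0\leftrightarrow1$ and $+\leftrightarrow-$.

For $l\in\mathbb Z$ put
\[D_i^{(l)}=\frac{x^{(l+1)\alpha_i}-s_i}{x^{\alpha_i}-1},\qquad
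D_i=D_i^{(0)},\qquad T_i=D_i^{(-1)}=D_i-1,\]
where the division is performed last. Directly from the definition,
\begin{equation}\label{eq:shift}
D_i^{(l)}-D_i^{(l-1)}=x^{l\alpha_i},\qquad
D_i^{(l)}x^\gamma=x^{s_i\gamma}D_i^{(l+(\gamma,\alpha_i))}.
\end{equation}
The operator $D_i$ projects onto the $s_i$-invariants, which $T_i$ kills. Both
families $D_i$ and $T_i$ satisfy the braid relations. Setting
$D_\sigma=T_\sigma=\sigma$, we obtain operators $D_y$ and $T_y$ for all signed
permutations $y$.

The $D_i$ are the left Demazure operators. They send $[\cO_{X_u}]$ to the class of
the larger of $X_u$ and $X_{s_iu}$; see \cite{MNS}. Since
$[\cO_{X_u}]=\sum_{v\leq u}I_v$ and $D_w=\sum_{v\leq w}T_v$, it follows that
\begin{equation}\label{eq:TI}
I_u=T_w[\cO_{\{E\}}],
\end{equation}
where $w$ is the increasing signed permutation that carries $E$ to the fixed point
of $u$. Hence, for $i<n$, the class $T_iI_u$ equals $I_{s_iu}$ if
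$u_iu_{i+1}=10$, equals $-I_u$ if $u_iu_{i+1}=01$, and is zero otherwise. Since
$s_i$ acts diagonally on $M$,
\begin{equation}\label{eq:leib}
T_i(f\boxtimes g)=T_if\boxtimes g+f\boxtimes T_ig+(1-x^{\alpha_i})\,T_if\boxtimes T_ig.
\end{equation}

From now on, words in subscripts are words in $1,+,-,0$. Think of the $i$-th
letter and the variable $x_i$ as occupying {\bf slot} $i$. The formulas above
involve only adjacent slots, or the last slot, so they define operators on words
of any length $N$. We write $f\otimes g$ for concatenation, with the variables of
$g$ shifted to its new slots. Define
\[\br{1}=x_1^{-1}I_1,\qquad\br{\pm}=I_\pm,\qquad\br0=x_1I_0,\qquad
\br{c_1\cdots c_N}=\br{c_1}\otimes\dots\otimes\br{c_N}.\]

\begin{Lemma}\label{lem:local}
Let $\eta,\eta'$ be opposite signs, let $c$ be any letter, and put $e=x_1/x_2$.
\begin{itemize}
\item[(a)] $T_1I_{1\eta}=I_{\eta1}$, \ $T_1I_{\eta0}=I_{0\eta}$, \
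$T_1I_{10}=(1-e)I_{01}+I_{+-}+I_{-+}$.
\item[(b)] The classes $\br{\eta\eta}$, $\br{0c}$, $\br{c1}$ are $s_1$-invariant,
and
\begin{gather*}
D_1\br{1\eta}=\br{\eta1},\qquad D_1\br{\eta0}=\br{0\eta},\qquad
D_1\br{\eta\eta'}=\br{01},\\
D_1\br{10}=\br{01}+e\bigl(\br{+-}+\br{-+}-\br{01}-\br{10}\bigr).
\end{gather*}
\item[(c)] $D_2D_1\br{101}=\br{011}$ and $D_1D_2\br{010}=\br{001}$.
\item[(d)] $T_2T_1(I_1\otimes\br{01})=T_2D_1(I_1\otimes\br{01})=\br{01}\otimes I_1$
and $T_1T_2(\br{01}\otimes I_0)=I_0\otimes\br{01}$.
\item[(e)] $D_2T_1I_{101}=I_{011}$.
\end{itemize}
\end{Lemma}

\begin{proof}
Formula \eqref{eq:leib} gives (a). It also gives $T_1I_{cc}=0$,
$D_1I_{\eta1}=D_1I_{0\eta}=0$, $D_1I_{\eta\eta'}=eI_{01}$ and
$D_1I_{01}=-eI_{01}$. Part (b) restates these identities using \eqref{eq:shift}.

By (b), $D_1\br{101}=\br{011}+x_2^{-1}g$, where $g$ is $s_2$-invariant. Since
$D_2(x_2^{-1}g)=x_3^{-1}T_2g=0$, the first identity in (c) follows. Similarly
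$D_2\br{010}=\br{001}+x_2g'$, where $g'$ is $s_1$-invariant, and $D_1(x_2g')=0$.

Part (d) follows from (c), using $D_2D_1x_1^{-1}=x_3^{-1}T_2T_1$,
$D_1D_2x_3=x_1T_1T_2$ and $T_2(I_1\otimes\br{01})=0$. Part (e) follows from (d)
and $T_2D_1(x_2/x_3)=(x_1/x_2)D_2T_1$.
\end{proof}

In slots $0,\dots,r$, define $\Delta_r=T_0T_1\cdots T_{r-1}I_{1^r0}$. In
particular, $\Delta_0=I_0$.

\begin{Lemma}\label{lem:delta}
The class $\Delta_r$ is $s_i$-invariant for $1\leq i<r$. For $r\geq1$, we have
$D_r(\Delta_r\otimes I_1)=\Delta_{r-1}\otimes I_{11}$ and
\begin{equation}\label{eq:trans}
\Delta_r=\Bigl(1-\frac{x_0}{x_r}\Bigr)\Delta_{r-1}\otimes I_1
+I_{+1^{r-1}-}+I_{-1^{r-1}+}+\frac{x_1}{x_r}\,I_1\otimes\Delta_{r-2}\otimes I_1 .
\end{equation}
The last term is omitted if $r=1$.
\end{Lemma}

\begin{proof}
The first claim follows from $T_iT_0\cdots T_{r-1}=T_0\cdots T_{r-1}T_{i-1}$, and
the second from Lemma~\ref{lem:local}(e).

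For \eqref{eq:trans}, expand $T_{r-1}I_{1^r0}$ by Lemma~\ref{lem:local}(a), and
apply $T_0\cdots T_{r-2}$. The only term that needs attention is
$-(x_{r-1}/x_r)I_{1^{r-1}01}$. Move $x_{r-1}$ to the left using
$T_ix_{i+1}=x_iT_i-x_{i+1}$. If $i\geq1$, the term in which $T_i$ is dropped is
$s_{i-1}$-invariant, so $T_{i-1}$ kills it. The term in which $T_0$ is dropped is
the last term of \eqref{eq:trans}.
\end{proof}

\subsection{Operators attached to alcoves}
Call $\theta\in\mathbb R^N$ {\bf generic} if $(\theta,\gamma)\notin\mathbb Z$ for
all roots $\gamma=\pm\varepsilon_i\pm\varepsilon_j$. The components of the set of
generic vectors are the {\bf alcoves}. An {\bf inversion} of $y$ is a positive root
$\gamma$ with $y\gamma<0$, where $y\varepsilon_i=\varepsilon_{y_i}$. For generic
$\theta$, define $D_y^\theta$ along a reduced word for $y$ by
\[D_\sigma^\theta=\sigma,\qquad
D_{s_i}^\theta=D_i^{(\lfloor(\theta,\alpha_i)\rfloor)},\qquad
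D_{gh}^\theta=D_g^{h\theta}D_h^\theta\quad\text{if }\ell(gh)=\ell(g)+\ell(h).\]
This depends on $\theta$ only through the {\bf floors}
$\lfloor(\theta,\gamma)\rfloor$ of the inversions $\gamma$ of $y$. It equals $D_y$
if these floors are all $0$, and $T_y$ if they are all $-1$.

\begin{Lemma}\label{lem:wall}
The operator $D_y^\theta$ does not depend on the reduced word. Moreover:
\begin{itemize}
\item[(a)] $D_y^\theta x^\gamma=x^{y\gamma}D_y^{\theta+\gamma}$ for
$\gamma\in\mathbb Z^N$.
\item[(b)] $D_g^{h\theta}D_h^\theta=0$ if $\ell(gh)<\ell(g)+\ell(h)$.
\item[(c)] Let $\gamma$ be a positive root. Suppose that the alcoves of $\theta$
and $\theta'$ are separated only by the wall $(\cdot,\gamma)=l$, and that
$(\theta,\gamma)<l<(\theta',\gamma)$. Then
\[D_y^\theta=\begin{cases}
D_y^{\theta'}-x^{-l\,y\gamma}D_{ys_\gamma}^{\theta'}&\text{if }\ell(ys_\gamma)=\ell(y)-1,\\
D_y^{\theta'}&\text{otherwise.}\end{cases}\]
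\end{itemize}
\end{Lemma}

\begin{proof}
For a fixed word, (a) follows from \eqref{eq:shift}. Commutation relations and
relations involving $\sigma$ are clear. To check $s_is_js_i=s_js_is_j$, use (a) to
translate $\theta$ so that its pairings with $\alpha_i$, $\alpha_j$ and
$\alpha_i+\alpha_j$ all lie in $(0,1)$, or all lie in $(-1,0)$. The relation is
then the braid relation for the $D_i$ or for the $T_i$.

For (b), multiply $h$ by the letters of $g$ one at a time. At the first drop in
length we obtain a factor $D_i^{(-l-1)}D_i^{(l)}$. It vanishes by \eqref{eq:shift}
and $T_iD_i=0$.

For (c), we may assume that $\gamma$ is an inversion of $y$. Write $y=gs_ih$ as a
reduced product with $h\gamma=\alpha_i$. Then
\[D_y^{\theta'}-D_y^\theta=D_g^{s_ih\theta}x^{l\alpha_i}D_h^{\theta'}
=x^{l\,g\alpha_i}D_g^{h(s_\gamma\theta+l\gamma)}D_h^{\theta'}.\]
The vector $s_\gamma\theta+l\gamma$ is the reflection of $\theta$ in the wall, so
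it lies in the alcove of $\theta'$. Since $g\alpha_i=-y\gamma$ and $gh=ys_\gamma$,
the claim follows from (b).
\end{proof}

\subsection{The class of a state}
Let $S$ be a state with signed permutation $y$ and shape $1^a\omega0^m$. Renumber
the indices so that $y$ is a signed permutation of $\{1,\dots,N\}$. For a marked
state at level $k$, the index $k$ then becomes $0$. Variables with smaller indices
are treated as scalars.

Call $\theta\in(-\frac12,0)^N$ {\bf standard} for $S$ if $\theta_i<\theta_j$
whenever $i\prec j$. For $i<j$, the root $\varepsilon_i-\varepsilon_j$ then has
floor $0$ if $j$ is low and $i$ is not in the tail. All other positive roots have
floor $-1$. With $\theta$ standard, define
\[[S]=D_y^\theta\bigl(I_{1^a}\otimes\br{\omega0^m}\bigr),\qquad
[S;r]=D_y^\theta\bigl(\Delta_r\otimes I_{1^{a-r}}\otimes\br{\omega0^m}\bigr).\]
In the second formula the class occupies slots $0,\dots,N$, and the operator acts
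on slots $1,\dots,N$. We will use two observations repeatedly.
\begin{itemize}
\item[(A)] If $\ell(ys_i)<\ell(y)$, the floor of $\alpha_i$ is $-1$, and $s_if=f$,
then $D_y^\theta f=0$.
\item[(B)] Suppose that $\theta$ is standard, and that $y$ increases on a set of
positions forming an interval of $\prec$. Then permuting those coordinates of
$\theta$ does not change $D_y^\theta$, because no inversion changes its floor.
\end{itemize}
By Lemma~\ref{lem:local}(b), $\br{0^m}$ is invariant under the type $D$ Weyl group
of the tail. (For its last generator, use $\sigma\br{00}=\br{01}$.) Hence (A) shows
that $[S]=0$ whenever $S$ is inadmissible.

\begin{Lemma}\label{lem:release}
Let $S$ be any state, let $r$ be a position in its head, and put
\[F_r=\Delta_{r-1}\otimes I_{1^{a-r+1}}\otimes\br{\omega0^m}.\]
Let $\theta$ be generic, and standard for $S$ except in the coordinate
$t=\theta_r$. Give $j\in L_1$, $\bar\jmath\in L_2$ and $j\in L_3$ the respective
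critical values $\theta_j-1$, $-1-\theta_j$ and $\theta_j$. Assume that
$-\frac32<t<-\frac12$, and that $t>\theta_j-1$ for all $j\neq r$ outside $L_1$. Let
$L$ consist of the items with critical value greater than $t$. Then
\[\frac{x_0}{x_{y_r}}\,D_y^\theta F_r=\sum(-1)^s\,\wt\cdot[S';h-1].\]
The sum is over the releases of $r$ along $L$ with admissible outcome $(S';h-1)$,
and $s$ is the number of exchanges in the chain.
\end{Lemma}

\begin{proof}
The critical values increase along $L_1L_2L_3$, so $L$ is a final segment. Raise
$t$ to a value in $(-\frac12,0)$ above all the low coordinates and below all the
other high coordinates. Walls are met exactly at the critical values of $L$, in
order. The corresponding positive roots are $\varepsilon_r-\varepsilon_j$ with
$j>r$, and $\varepsilon_r+\varepsilon_j$. Thus each wall is crossed in the
direction of Lemma~\ref{lem:wall}(c), with $l=-1$ on $L_1L_2$ and $l=0$ on $L_3$.

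Applying that lemma at each wall gives a sum over $r$-chains, with sign $(-1)^s$.
An exchange with $l=-1$ that replaces the entry $u$ in position $r$ by $v$
contributes $x_u/x_v$. An exchange with $l=0$ contributes $1$. Together with
$x_0/x_{y_r}$, these factors telescope to the weight of the release.

It remains to evaluate $D_{y'}^{\theta'}F_r$, where $y'$ is the result of the
chain. Here $\theta'$ is standard, except that coordinate $r$ is the smallest in
the head. If $y'_{r-1}>y'_r$, the operator has the right factor $D_{r-1}$, and
$D_{r-1}F_r=F_{r-1}$ by Lemma~\ref{lem:delta}. We obtain an expression of the same
form, with the entry moved one step left and $r$ replaced by $r-1$. Continue until
the entry stops, in position $h$.

Any remaining descent of the head is at some $i\neq h-1$. There the floor is $-1$
and $F_h$ is $s_i$-invariant, so the term vanishes by (A). The same holds for a
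failure of admissibility in a pair or in the tail. Otherwise the outcome is
admissible, and the term is $[S';h-1]$ by (B).
\end{proof}

Let $\rho_p=s_p\cdots s_{N-1}\sigma s_{N-1}\cdots s_p$ be the sign change in
position $p$. This word is reduced. Let $P$ be the additive span of the classes
$\br c\otimes g$, where $c$ is a letter and $g$ does not involve the variable of
the first slot.

\begin{Lemma}\label{lem:trip}
Let $f=\br{\omega0^m}$ occupy slots $2,\dots,N$, and let $\theta$ be standard for
the shape $1\omega0^m$.
\begin{itemize}
\item[(a)] $D_{\rho_1}^\theta(g\otimes f)=T_{\rho_1}(g\otimes f)$ for every class
$g$ in the first slot.
\item[(b)] $T_{\rho_1}(I_1\otimes f)=I_0\otimes f$. In particular,
$D_{\rho_1}\br{10^m}=\br{0^{m+1}}$.
\item[(c)] $T_{\rho_1}(\br\pm\otimes f)=0$ if $N>1$.
\item[(d)] $T_{\rho_1}(\br1\otimes f)\in P$.
\end{itemize}
\end{Lemma}

\begin{proof}
(a) We have $D_{\rho_1}^\theta=T_1\cdots T_{N-1}\sigma E_{N-1}\cdots E_1$, where
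$E_{j-1}$ is $D_{j-1}$ if $j$ is low and $T_{j-1}$ otherwise. If $j$ is an opener,
then $E_jE_{j-1}=T_jT_{j-1}+T_j$. The last term kills the pair in slots $j,j+1$,
which is still untouched.

It remains to treat the factors belonging to the tail, so we may assume that
$\omega$ is empty. Move $\theta_1$ below the coordinates of the tail. This turns
the operator into $T_{\rho_1}$. By Lemma~\ref{lem:wall}(c), each correction term is
indexed by some $\rho_1s_{\varepsilon_1-\varepsilon_j}$. Such an element has
$\bar1$ in its tail, so the term vanishes by (A).

(b) If $m=0$, the first identity follows from Lemma~\ref{lem:local}(a),(d): the
letter $1$ passes each block, is flipped by $\sigma$, and passes back. The second
identity follows from the first, since $D_{\rho_1}x_1^{-1}=x_1T_{\rho_1}$.

The operator $T_{\rho_1}$ commutes with $\sigma$ and with $D_i$ for $i\geq2$,
because the corresponding group elements commute and their lengths add. So (b) for
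a given $m$ follows once we know that
\begin{equation}\label{eq:tail}
\br{0^m}\text{ is obtained from }\br{01}^{\otimes m/2}
\text{ by applying operators $D_i$ and $\sigma$}.
\end{equation}
In turn, (b) for $m$ gives $\br{0^{m+2}}=D_{\rho_2}\br{010^m}$, and hence
\eqref{eq:tail} for $m+2$. Both statements follow by induction.

(c), (d) By \eqref{eq:tail} and the same commutation, we may assume $m=0$. We use
induction on $N$, the case $N=1$ being clear. Write $P'$ for the analogue of $P$
in slots $2,\dots,N$.

Suppose that $\omega$ begins with a sign $\eta$, and let $\eta'$ be the opposite
sign. We have $T_{\rho_1}=T_1T_{\rho_2}T_1$ and
\[T_1\br{\eta\eta}=0,\qquad T_1\br{\eta'\eta}=\br{01}-\br{\eta'\eta},\qquad
T_1\br{1\eta}=\br{\eta1}-\br{1\eta}.\]
By induction, $T_{\rho_2}$ takes the two terms with second letter $1$ into
$\br0\otimes P'$ and $\br\eta\otimes P'$. By Lemma~\ref{lem:local}(b), $T_1$ kills
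the first of these groups and maps the second into $P$. The two terms with second
letter $\eta$ are killed by $T_{\rho_2}$ unless $N=2$. In that case we use
$T_1\br{\eta'\eta'}=0$ and $T_1\br{1\eta'}\in P$.

Suppose that $\omega$ begins with $01$. We have
$T_{\rho_1}=T_1T_2T_{\rho_3}T_2T_1$. Lemma~\ref{lem:local} gives
$T_2T_1\br{\eta01}=0$, which proves (c). It also gives
\[T_2T_1\br{101}=g\otimes\br1,\qquad\text{where }g=\br{01}-D_1\br{10}.\]
By induction, it suffices to prove that $T_1T_2(g\otimes\br c)\in P$ for each
letter $c$. Both $D_1\br{10c}$ and
$D_2D_1\br{10c}=D_2D_1D_2\br{10c}=D_1D_2D_1\br{10c}$ are $s_1$-invariant. Thus
$T_1T_2D_1\br{10c}=0$. Finally, $T_1T_2\br{01c}$ is zero for $c\neq0$, and equals
$\br0\otimes g$ for $c=0$.
\end{proof}

\section{The class of the initial state}

Write $I_\nu$ for the boundary ideal class of $X_\nu$. The $I_\nu$ form the basis
dual to the $\cO^\nu$ under the Euler characteristic pairing \cite{Brion}. Let
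$\GW_d$ denote the three-point, genus zero, equivariant $K$-theoretic
Gromov-Witten invariant of degree $d$.

Set $m=2d$ and $a=n-m$. For $d\geq1$, let $Y_d$ be the variety of isotropic
$a$-planes, and let $Y_0=X$. Thus $Y_1$ parametrizes the lines in $X$. Put
\[Z_d=\{(U,V_1,V_2,V_3)\in Y_d\times X^3:U\subseteq V_1\cap V_2\cap V_3\},\]
with projections $\pi_1,\pi_2,\pi_3$ to $X$. We use two known results. The first is
the ``quantum equals classical'' theorem (\cite[Section~7]{BM}; see also
\cite{BCMP3}), which says that
\begin{equation}\label{eq:qc}
\GW_d(f_1,f_2,f_3)=\chi(Z_d,\pi_1^*f_1\cdot\pi_2^*f_2\cdot\pi_3^*f_3).
\end{equation}
The second is \cite[Proposition~3.2]{BCMP2}. Let $\psi$ be the self-adjoint
operator on $K_\TT(X)$ given by pull-back and push-forward along
$\{(U,V,V')\in Y_1\times X^2:U\subseteq V\cap V'\}$. Then, with $\GW_{-1}=0$,
\begin{equation}\label{eq:psi}
C_{\lambda,\mu}^{\nu,d}=\GW_d(\cO^\lambda,\cO^\mu,I_\nu)
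-\GW_{d-1}(\cO^\lambda,\cO^\mu,\psi I_\nu).
\end{equation}

\begin{Proposition}\label{prop:geom}
$\displaystyle[S(\nu,d)]=\sum_{\lambda,\mu}C_{\lambda,\mu}^{\nu,d}\,I_{\lambda\circ\mu}$.
\end{Proposition}

\begin{proof}
Let $H\subset Z_d$ be the reduced divisor on which $\dim(V_1\cap V_2)>a$. It is
empty if $d=0$. This is a three-point version of the divisor $Z_{d-1,1}$ of
\cite{BCMP3}. We first show that, for $d\geq1$, the subtracted term in
\eqref{eq:psi} is the Euler characteristic of
$\pi_1^*\cO^\lambda\cdot\pi_2^*\cO^\mu\cdot\pi_3^*I_\nu$ over $H$.

By \eqref{eq:qc}, that term is the corresponding Euler characteristic over the
smooth variety
\[\{(U',V_1,V_2,V',U'',V_3):(U',V_1,V_2,V')\in Z_{d-1},\ U''\in Y_1,\
U''\subseteq V'\cap V_3\}.\]
This variety maps birationally onto
\[\Sigma=\{(U',V_1,V_2,V_3)\in Y_{d-1}\times X^3:U'\subseteq V_1\cap V_2,\
\dim(U'\cap V_3)\geq a\}.\]
Indeed, where $\dim(U'\cap V_3)=a$, the unique preimage has
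$U''=V_3\cap(U')^\perp$ and $V'=U'+U''$.

Now enlarge a point of $\Sigma$ by choosing an $a$-plane $U\subseteq U'\cap V_3$.
This gives another smooth variety, which maps birationally onto $\Sigma$. It also
maps birationally onto $H$, since $U'=V_1\cap V_2$ at a general point of $H$. Both
$\Sigma$ and $H$ are locally products of a smooth variety and a Schubert variety,
so they have rational singularities. Hence the four Euler characteristics agree.

It follows that the right side of the proposition is $\Phi(I_\nu)$, where
\[\Phi(f)=(\pi_1,\pi_2)_*\bigl([\cO(-H)]\cdot\pi_3^*f\bigr).\]
The map $\Phi$ is $R$-linear and is built from $SO(2n)$-equivariant data. It
therefore commutes with the left action of the Weyl group, and so with the $T_i$.
By \eqref{eq:TI}, $\Phi(I_\nu)=T_w\Phi([\cO_{\{E\}}])$, where $w=w_1\cdots w_n$.

The fiber $\pi_3^{-1}(E)$ is a homogeneous bundle over the Grassmannian of
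$a$-planes in $E$. Its fiber over ${\rm span}(e_1,\dots,e_a)$ is $X'\times X'$,
where $X'\cong OG(m,2m)$ is the Schubert variety with binary word $1^a0^m$. Let
$F\in M$ be the class of the restriction of $\cO(-H)$ to $X'\times X'$. It is
invariant under the subgroup $\mathfrak S_a\times\mathfrak S_m$ of the symmetric
group $\mathfrak S_n$. Localization on the Grassmannian gives
\[\Phi([\cO_{\{E\}}])=\sum_{g\in\mathfrak S_n/(\mathfrak S_a\times\mathfrak S_m)}
g\left(\frac{F}{\prod_{i\leq a<j}(1-x_j/x_i)}\right)=D_zF,\]
where $z=(m+1,\dots,n,1,\dots,m)$. The second equality is the usual symmetrization
formula for Demazure operators.

We claim that $F=I_{1^a}\otimes\br{0^m}$. This is clear if $m=0$. Otherwise $H$
meets each slice $\{V\}\times X'$ and $X'\times\{V\}$ in a translate of the
Schubert divisor. So $F$ and $I_{1^a0^m}$ come from isomorphic line bundles on
$X'\times X'$, and they differ by a character. On the open cell of $X'\times X'$,
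the spaces $V_1,V_2$ are graphs of skew-symmetric $m\times m$ matrices $A_1,A_2$.
There the boundary ideal is generated by $1$. The ideal of $H$ is generated by the
Pfaffian of $A_1-A_2$, a function of weight
$-(\varepsilon_{a+1}+\dots+\varepsilon_n)$. Hence $F=x_{a+1}\cdots x_nI_{1^a0^m}$,
as claimed.

Finally, the signed permutation of $S(\nu,d)$ is the reduced product $wz$. For
standard $\theta$, the inversions of $z$ have floor $0$. The inversions of $w$ all
have the form $\varepsilon_i+\varepsilon_j$, so they have floor $-1$ with respect
to $z\theta$. Thus $[S(\nu,d)]=T_wD_zF=\Phi(I_\nu)$.
\end{proof}

\section{Proofs of the main results}

Give each move a sign. If its chain has $s$ exchanges, the sign is $(-1)^s$ for
(U6), (U7) and the second option of (U4), and it is $(-1)^{s-1}$ for (M4). The sign
is $-1$ for (M3) and for the first option of (U4). All other moves have sign $+1$.

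\begin{Proposition}\label{prop:rec}
The class of an admissible state at level $k\leq n$, marked or not, is the sum over
the allowed moves of
\[{\rm sign}\cdot{\rm weight}\cdot(\text{class of the outcome}).\]
Here the class of the outcome is preceded by $I_c\,\otimes$ if the move writes the
letter $c$.
\end{Proposition}

\begin{proof}
Use the renumbering of Section~3.3, and let $\theta$ be standard.

\medskip\noindent{\bf Case I}: a marked state $(S;r)$. If $r=0$, then
$[S;0]=I_0\otimes[S]$, which is (M0). If $r\geq1$, substitute \eqref{eq:trans} into
the definition of $[S;r]$.

By Lemma~\ref{lem:wall}(a), the first term of \eqref{eq:trans} contributes
\[[S;r-1]-\frac{x_0}{x_{y_r}}D_y^{\theta-\varepsilon_r}F_r .\]
Lemma~\ref{lem:release} applies with $L=L_1L_2L_3$. The empty chain combines with
$[S;r-1]$ to give (M3). The other chains give (M4).

For the remaining terms, let $S'$ be an outcome of (M1) or (M2). Its signed
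permutation is a reduced product $yg$, where $g$ permutes $\{1,\dots,a\}$. Let
$\theta'$ be standard for $S'$. The positions $1,\dots,a$ form an interval of the
order $\prec$ of $S'$, and $g\theta'$ is standard for $S$ up to a permutation of
these coordinates. By (B), $D_{yg}^{\theta'}=D_y^\theta D_g^{\theta'}$.

For (M1), Lemma~\ref{lem:local}(a) gives
\[D_g^{\theta'}I_{1^{a-1}\eta}=T_r\cdots T_{a-1}I_{1^{a-1}\eta}=I_{1^{r-1}\eta1^{a-r}}.\]
For (M2), the last $a-r$ letters $1$ first pass the pair, by
Lemma~\ref{lem:local}(d). This gives
\begin{align*}
D_g^{\theta'}(I_{1^{a-2}}\otimes\br{01})
&=D_1\cdots D_{r-2}(I_{1^{r-2}}\otimes\br{01}\otimes I_{1^{a-r}})\\
&=(x_1/x_r)\,\Delta_{r-2}\otimes I_{1^{a-r+1}}.
\end{align*}
So the last three terms of \eqref{eq:trans} give exactly (M1) and (M2).

\medskip\noindent{\bf Case II}: an unmarked state with $y_p=1$. Put
$B=I_{1^a}\otimes\br{\omega0^m}$ and $c=s_1\cdots s_{p-1}$. We have a reduced
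product $y=y'c$ in which $y'$ fixes $1$, and
\begin{equation}\label{eq:peel}
[S]=D_{y'}^{c\theta}\,D_c^\theta B .
\end{equation}
The operator $D_{y'}^{c\theta}$ acts only on slots $2,\dots,N$. It is the operator
given by $y$ and $\theta$ with their $p$-th entries deleted. By admissibility, $p$
is the first position of the head, the position of a signed entry, an opener, or
the first position of the tail.

If $p$ is in the head, then $c$ is the identity, and we obtain (U1).

Suppose that $p$ carries a sign $\eta$. Then $D_c^\theta=T_1\cdots T_{p-1}$. If
$p=a+1$, Lemma~\ref{lem:local}(a) gives (U3). If the preceding block has the same
sign or is a pair, then $[S]=0$, since $T_1\br{\eta\eta}=0$ and
$T_1T_2\br{01\eta}=0$. If it has the opposite sign, then Lemma~\ref{lem:local}(b)
and (B) give
\[[S]=D_{ys_{p-1}}^\theta(B'-B),\]
where $B'$ has $\br{01}$ in place of the two signs. The term $-B$ is the first
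option of (U4). For the term $B'$, lower $\theta_{p-1}$ until $\theta$ is standard
for the new shape. It passes exactly the $\theta_j$ with $j<p-1$, in
$\prec$-decreasing order. Each time, $(\theta,\varepsilon_j-\varepsilon_{p-1})$
increases through $0$. Lemma~\ref{lem:wall}(c) now gives the second option of (U4).

Suppose that $p$ is an opener, and write $\omega=\omega_1\,01\,\omega_2$
accordingly. Then $D_c^\theta=D_1\cdots D_{p-1}$. By Lemma~\ref{lem:local}(b),(c),
the letter $\br0$ passes each block of $\omega_1$. Renumbering the slots from $0$
and using \eqref{eq:shift}, we get
\begin{equation}\label{eq:open}
D_c^\theta B=x_0\,\Delta_a\otimes\br{\omega_1\,1\,\omega_2\,0^m}
=x_0\,D_g\bigl(x_{a+1}^{-1}\,\Delta_a\otimes I_1\otimes\br{\omega_1\omega_20^m}\bigr).
\end{equation}
Here $g$ moves position $a+1$ across $\omega_1$, and the second equality uses
Lemma~\ref{lem:local}(b),(c) again. Let $\theta'=g^{-1}c\theta$, restricted to the
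slots after $0$. Its coordinate $a+1$ is that of the closer, which exceeds all the
coordinates of $\omega_1$. So $D_g=D_g^{\theta'}$.

By Lemma~\ref{lem:wall}(b), the class \eqref{eq:peel} vanishes unless the product
$y'g$ is reduced, that is, unless every inversion of $g$ is an inversion of $y'g$.
This is the inequality required in (U6). When it holds,
\begin{equation}\label{eq:rel}
[S]=\frac{x_0}{x_{(y'g)_{a+1}}}\,D_{y'g}^{\theta'-\varepsilon_{a+1}}F_{a+1},
\end{equation}
where $F_{a+1}$ refers to the new shape. Lemma~\ref{lem:release} applies with
$L=L_1'L_2L_3$ and gives (U6).

Suppose that $p$ is the first position of the tail. Using also
Lemma~\ref{lem:trip}(b), we get in place of \eqref{eq:open}
\[D_c^\theta B=x_0\,\Delta_a\otimes\br{\omega0^{m-1}}
=x_0\,D_g\bigl(x_{a+1}^{-1}\,\Delta_a\otimes I_1\otimes\br{\omega0^{m-2}}\bigr).\]
Now $g$ moves position $a+1$ across $\omega$ and then changes its sign. Thus
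$\theta'_{a+1}=-\theta_{p+1}$, which exceeds the absolute value of every other
coordinate of $\theta'$. Again $D_g=D_g^{\theta'}$. The product $y'g$ is reduced
exactly when $\overline{y_{p+1}}$ exceeds the body entries, the later tail entries,
and the bars of the later tail entries. The conditions on the tail hold by
admissibility, and the remaining condition is that of (U7). Formula \eqref{eq:rel}
holds as before. This time $\theta'_{a+1}-1$ exceeds all the critical values of
$L_1L_2$, so Lemma~\ref{lem:release} applies with $L=L_3$ and gives (U7).

\medskip\noindent{\bf Case III}: an unmarked state with $y_p=\bar1$. Formula
\eqref{eq:peel} holds with $c=s_1\cdots s_{p-1}\rho_p$. By admissibility, $p$ is the
last position of the head, the position of a signed entry, or a closer. In each
case $p$ is high, so Lemma~\ref{lem:trip}(a) gives
\[D_c^\theta B=T_1\cdots T_{p-1}T_{\rho_p}B.\]

If $p=a$, this is $\Delta_{a-1}\otimes\br{\omega0^m}$ by Lemma~\ref{lem:trip}(b),
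and we obtain (U2).

If $p$ is a closer, then $T_{\rho_p}B$ is $s_{p-1}$-invariant, by
Lemmas~\ref{lem:trip}(d) and~\ref{lem:local}(b). So $[S]=0$.

If $p$ carries a sign and $p<N$, then $[S]=0$ by Lemma~\ref{lem:trip}(c). If $p$
carries a sign and $p=N$, then $\theta_N$ is the coordinate of least absolute
value, so $\sigma\theta$ and $\theta$ lie in the same alcove. Hence
$[S]=D_{y\sigma}^\theta(\sigma B)$, which is (U5).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
If $S(\nu,d)$ is inadmissible, both sides vanish, by (A) and
Proposition~\ref{prop:geom}. Otherwise apply Proposition~\ref{prop:rec} repeatedly.
The process ends, and the empty state has class $1$. By
Proposition~\ref{prop:geom}, $C_{\lambda,\mu}^{\nu,d}$ is the sum of
${\rm sign}(\mathcal R)\,\wt(\mathcal R)$ over the reductions that write
$\lambda\circ\mu$. Here ${\rm sign}(\mathcal R)$ is the product of the signs of the
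moves. We must show that it equals $(-1)^{|\nu|-|\lambda|-|\mu|}$.

For a word $u$ of length $n$, let $|u|=\sum_i(n-i)\zeta(u_i)$, where $\zeta(0)=2$,
$\zeta(\pm)=1$ and $\zeta(1)=0$. Suppose that the letters written so far form the
word $u$. Define the {\bf degree} to be
\[\ell(y)+|u\,\sh(S)|\quad\text{at }S,\qquad\qquad
\ell(y)+|u\,0\,\sh(S)|-r\quad\text{at }(S;r).\]
At $S(\nu,d)$ the degree is $|\nu|+am+m(m-1)=|\nu|+d(2n-2)$. At the end of the
reduction it is $|\lambda\circ\mu|=|\lambda|+|\mu|$. So it suffices to check that
the sign of each move is $-1$ raised to the change in degree.

Count the mark of an unmarked state as $0$. Regard a release of $r$ as first
setting the mark to $r-1$. Each step of the final slide then lowers both the length
and the mark by one, and preserves the degree. Before any chain is applied, the
moves make the following changes, where $N,a,m,r$ refer to the state before the
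move.
\[\begin{array}{c|c|c|c}
\text{move}&\ell(y)&|\cdot|&\text{mark}\\ \hline
\text{U1, U5, M0}&0&0&0\\
\text{U2}&a+1-2N&2N-2&a-1\\
\text{U3}&-a&a&0\\
\text{U4, first option}&-1&0&0\\
\text{U4, second option}&-1&1&0\\
\text{U6}&-a&2a&a\\
\text{U7}&2(m-2)-a&2a-2(m-2)&a\\
\text{M1}&a-r&-a&-r\\
\text{M2}&2a-r-2&2-2a&-r\\
\text{M3, M4}&0&0&-1
\end{array}\]
Thus the degree changes by $-1$ for the first option of (U4), by $+1$ for (M3) and
(M4), and by $0$ otherwise. A chain with $s$ exchanges lowers it by a further $s$.
This matches the signs of the moves.\qed

\subsection{Proof of Corollaries~\ref{cor:count} and~\ref{cor:pos}}
The non-equivariant constants are obtained by setting every $x_i=1$. The weight of
(M3) then becomes $0$, and all other weights become $1$. This proves
Corollary~\ref{cor:count}.

Every weight at level $k$ is $1$, $x_k/x_v$ or $x_k/x_v-1$, where $k<v<\bar k$. The
root $\varepsilon_k-\varepsilon_v$ is positive, so $x_k/x_v$ is a product of factors
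$1+(x^{\alpha_i}-1)$. Hence each weight lies in
$\mathbb N[x^{\alpha_1}-1,\dots,x^{\alpha_n}-1]$. This proves
Corollary~\ref{cor:pos}.\qed

\begin{thebibliography}{99}
\bibitem{AP} P.~Achinger and N.~Perrin, \emph{Spherical multiple flags}, in
Schubert calculus---Osaka 2012, Adv. Stud. Pure Math. {\bf 71} (2016).
\bibitem{AGM} D.~Anderson, S.~Griffeth and E.~Miller, \emph{Positivity and Kleiman
transversality in equivariant $K$-theory of homogeneous spaces}, J. Eur. Math. Soc.
{\bf 13} (2011).
\bibitem{Brion} M.~Brion, \emph{Positivity in the Grothendieck group of complex
flag varieties}, J. Algebra {\bf 258} (2002).
\bibitem{Buch} A.~Buch, \emph{Mutations of puzzles and equivariant cohomology of
two-step flag varieties}, Ann. of Math. {\bf 182} (2015).
\bibitem{BCMP1} A.~Buch, P.-E.~Chaput, L.~Mihalcea and N.~Perrin, \emph{Finiteness
of cominuscule quantum $K$-theory}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 46} (2013).
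\bibitem{BCMP2} A.~Buch, P.-E.~Chaput, L.~Mihalcea and N.~Perrin, \emph{A Chevalley
formula for the equivariant quantum $K$-theory of cominuscule varieties}, Algebr.
Geom. {\bf 5} (2018).
\bibitem{BCMP3} A.~Buch, P.-E.~Chaput, L.~Mihalcea and N.~Perrin, \emph{Positivity
of minuscule quantum $K$-theory}, arXiv:2205.08630.
\bibitem{BCP} A.~Buch, P.-E.~Chaput and N.~Perrin, \emph{Seidel and Pieri products
in cominuscule quantum $K$-theory}, arXiv:2308.05307.
\bibitem{BM} A.~Buch and L.~Mihalcea, \emph{Quantum $K$-theory of Grassmannians},
Duke Math. J. {\bf 156} (2011).
\bibitem{CTY} E.~Clifford, H.~Thomas and A.~Yong, \emph{$K$-theoretic Schubert
calculus for $OG(n,2n+1)$ and jeu de taquin for shifted increasing tableaux},
J. Reine Angew. Math. {\bf 690} (2014).
\bibitem{FGX} N.~Fan, P.~Guo and R.~Xiong, \emph{Bumpless pipe dreams meet
puzzles}, arXiv:2309.00467.
\bibitem{GKM} V.~Gorbounov, C.~Korff and L.~Mihalcea, \emph{Quantum $K$-structure
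constants and cylindric Grothendieck polynomials for Grassmannians},
arXiv:2610.31607.
\bibitem{Ham} J.~Hamlin, \emph{Hook multiplication in the quantum $K$-theory of
Grassmannians}, arXiv:2601.08038.
\bibitem{Las} A.~Lascoux, \emph{Transition on Grothendieck polynomials}, in Physics
and combinatorics (Nagoya, 2000), World Scientific, 2001.
\bibitem{LP} C.~Lenart and A.~Postnikov, \emph{Affine Weyl groups in $K$-theory and
representation theory}, Int. Math. Res. Not. (2007).
\bibitem{LS} C.~Lenart and F.~Sottile, \emph{A Pieri-type formula for the
$K$-theory of a flag manifold}, Trans. Amer. Math. Soc. {\bf 359} (2007).
\bibitem{MNS} L.~Mihalcea, H.~Naruse and C.~Su, \emph{Left Demazure-Lusztig
operators on equivariant (quantum) cohomology and $K$-theory}, Int. Math. Res. Not.
(2022).
\bibitem{PY} O.~Pechenik and A.~Yong, \emph{Equivariant $K$-theory of
Grassmannians}, Forum Math. Pi {\bf 5} (2017).
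\bibitem{Ram} A.~Ram, \emph{Alcove walks, Hecke algebras, spherical functions,
crystals and column strict tableaux}, Pure Appl. Math. Q. {\bf 2} (2006).
\end{thebibliography}

\end{document}
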